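\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{algorithm}{\sc Algorithm}

\newcommand{\R}{\mathrm{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Reps}{\R\langle\eps\rangle}
\newcommand{\Zer}{\mathrm{Zer}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\card}{\mathrm{card}}
\newcommand{\RM}{\mathrm{RM}}

\begin{document}

\title{Divide and conquer roadmaps by penalty functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Basu and Roy on the complexity of
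computing a roadmap of an arbitrary real algebraic set. The proof also improves
their bound. For the zero set of a polynomial of degree $d$ in $k$ variables
over a real closed field, our deterministic algorithm uses $(kd)^{O(k\log k)}$
arithmetic operations, in place of $(k^{\log k}d)^{O(k\log^2k)}$. The recursion
acts on a single non-negative polynomial, to which each step adds a sum of
squares. It needs one infinitesimal and no assumption of smoothness,
boundedness or general position. The whole recursion is described by one
existential formula in $O(k\log k)$ variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\R$ is a real closed field, $\D\subset\R$ is an ordered domain,
and $V=\Zer(P,\R^k)$ is the zero set of a polynomial
$P\in\D[X_1,\ldots,X_k]$ of degree at most $d$. We assume $d\ge1$ and $k\ge2$,
the univariate case being elementary. We want to count the semi-algebraically
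connected components of $V$, and to join two given points by a path in $V$
whenever this is possible. The complexity of an algorithm is its number of
arithmetic operations and sign tests in $\D$. Since the work of Canny
\cite{Canny}, these problems have been approached through the following notion.

\begin{definition}
A \emph{roadmap} of $V$ is a semi-algebraic set $M\subset V$ with
$\dim M\le1$ and the following two properties.
\begin{itemize}
\item[$\RM_1$] Each semi-algebraically connected component of $V$ meets $M$ in
a non-empty, semi-algebraically connected set.
\item[$\RM_2$] For each $c\in\R$, the set $M$ meets all the semi-algebraically
connected components of $V\cap\{X_1=c\}$.
\end{itemize}
\end{definition}

Roadmap algorithms replace $V$ by the union of a polar variety and finitely
many fibers of a projection, and then recurse. Lowering the dimension by one at
each step leads to the complexity $d^{O(k^2)}$ \cite{BPR00}. Safey El Din and
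Schost \cite{SS11} showed that larger steps are possible, which led to the
bound $d^{O(k^{3/2})}$ for all algebraic sets \cite{BRSS}. Basu and Roy
\cite{BR} halved the dimension at each step and obtained
$(k^{\log k}d)^{O(k\log^2k)}$. To our knowledge theirs is the only earlier
proof of such a bound for arbitrary algebraic sets. The bound
$(kd)^{O(k\log k)}$ is reached in \cite{SS17} by a randomized algorithm, under
smoothness and boundedness assumptions. That approach is extended to unbounded
smooth sets in \cite{PSS}.

Our main result is the following. The representations of points and curve
segments are recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
There are deterministic algorithms for the following tasks.
\begin{itemize}
\item Given $P$ and a set $\mathcal A\subset V$ of $m$ points, described by
real univariate representations of degrees $D_1,\ldots,D_m$, compute a roadmap
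of $V$ containing $\mathcal A$, with complexity
\[
\Big(1+\sum_{i=1}^m D_i^{O(1)}\Big)(kd)^{O(k\log k)}.
\]
The output consists of $(m+1)(kd)^{O(k\log k)}$ points and curve segments, of
degrees at most $\max(1,D_1,\ldots,D_m)^{O(1)}(kd)^{O(k\log k)}$.
\item Given $P$, count the semi-algebraically connected components of $V$,
with complexity $(kd)^{O(k\log k)}$.
\item Given $P$ and two points of $V$, described by real univariate
representations of degrees $D_1,D_2$, decide whether a semi-algebraic path in
$V$ joins them, and compute one if so. The complexity, and the size and degrees
of the output, are at most $\max(D_1,D_2)^{O(1)}(kd)^{O(k\log k)}$.
\end{itemize}
\end{theorem}

Each of these bounds implies the corresponding bound in the main theorem of
Basu and Roy \cite[Theorem 1.2]{BR}. The same proof sharpens their two
companion results \cite[Theorems 1.4 and 1.5]{BR}.

\begin{theorem}\label{thm:mainbis}
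Let $2\le k'\le k$ be given, and suppose that the projection of $V$ to the
first $k'$ coordinates has finite fibers. Then Theorem~\ref{thm:main} holds
with $\log k'$ in place of $\log k$.
\end{theorem}

\begin{corollary}\label{cor:length}
Let $\R=\mathbb R$, and let $C$ be a connected component of $V$ lying in the
unit ball. Any two points of $C$ are joined by a semi-algebraic path in $C$
whose length, number of segments and degrees are at most $(kd)^{O(k\log k)}$.
\end{corollary}

The obstacle to halving the dimension is that a polar variety does not inherit
the good properties of the original set. In \cite{BR} these properties are
restored at every level, by means of four new infinitesimals, a covering by
charts given by minors, pseudo-critical values, and closest pairs of points
which glue the charts. We avoid all of these, as follows.
\begin{enumerate}
\item We work only with sublevel sets of polynomials on the whole affine space.
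Write $x=(y,z)$. The polar variety $\{\nabla_zf=0\}$ is replaced by the
polynomial $f+\lambda\|\nabla_zf\|^2$, and the fiber $\{y=y_0\}$ by
$f+\lambda\|y-y_0\|^2$, with $\lambda$ large. So the subproblems have the same
form as the problem, and the degree only doubles.
\item The only special points needed are ordinary critical points. The leading
terms of our polynomials show that there are finitely many.
\item The construction does not depend on which sublevel set is considered.
Hence unbounded sets need no separate treatment.
\item The recursion is never executed. We write it as one existential formula
and eliminate the quantifiers once, so there are no towers of algebraic numbers
or of infinitesimals.
\end{enumerate}

Several ingredients are borrowed. The halving scheme is that of
\cite{BR,SS17}. Proposition~\ref{prop:conn} is a variant of the connectivity
results of \cite{SS11,BRSS} and \cite[Section 3]{BR}. Its proof uses their
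sweeping argument and, as in \cite{BR}, minimizers in the fibers. Adding pure
powers of the variables to make critical sets finite is a standard device
\cite[Chapter 12]{BPR}, and quadratic penalties go back to Courant
\cite{Courant}. Critical points of one function on the ambient space are used
for connectivity in \cite{HRSS}, where they are joined by gradient
trajectories. In Proposition~\ref{prop:limit} we recover a polynomial from a
differential equation by expanding it at a non-singular point, an idea used in
list decoding by Kopparty \cite{Kop}. The proofs below rely only on the
textbook results stated in Sections~\ref{sec:facts} and~\ref{sec:prelim}.

Section~\ref{sec:critical} collects facts about critical points, and
Section~\ref{sec:conn} proves the connectivity result. Section~\ref{sec:tree}
defines the tree and the curve attached to it. Section~\ref{sec:algo} gives the
algorithms and proves the theorems. The Annex concerns the format of the
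output.

\section{Critical points of polynomials}\label{sec:critical}

\subsection{Notation and standard facts}\label{sec:facts}

The words \emph{connected}, \emph{component} and \emph{path} are meant in the
semi-algebraic sense, and \emph{compact} means semi-algebraic, closed and
bounded. Two points are \emph{joined in} a set if that set contains a path
between them. A semi-algebraic set has finitely many components, each of them
path connected, and continuous semi-algebraic maps send compact sets to compact
sets \cite[Chapter 2]{BCR}.

We write $\partial_j=\partial/\partial X_j$ and $\Crit(f)=\{\nabla f=0\}$. For
$J\subset[1,k]$, the projection to the coordinates indexed by $J$ is $\pi_J$,
and ``$j\notin J$'' means $j\in[1,k]\setminus J$. For a polynomial $f$ and
$c\in\R$ we have the following facts.
\begin{itemize}
\item[(F1)] If $\{f\le c\}$ is bounded, then every component of $\{f\le c\}$ or
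of $\{f<c\}$ contains a critical point of $f$. (Minimize $f$ on its closure.)
\item[(F2)] If $f(x)\le c$ and $\nabla f(x)\ne0$, then $x$ lies in the closure
of exactly one component of $\{f<c\}$. (By the inverse function theorem
\cite[Section 2.9]{BCR}, $f$ is a local coordinate at $x$.)
\item[(F3)] If $S,A,A'$ are semi-algebraic, then so is the set of $c$ for which
some component of $S\cap\{f\le c\}$ meets both $A$ and $A'$. (This follows from
Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR}.)
\end{itemize}

\begin{notation}
Let $\Reps$ be the real closed field of algebraic Puiseux series in a positive
infinitesimal $\eps$. For scalars or vectors over $\Reps$, write $u\preceq v$
if $\|u\|\le c\|v\|$ for some $c\in\R$. Each $x\preceq1$ has a limit $\lim x$,
obtained by setting $\eps=0$. For $A\subset\Reps^k$, put
$\lim A=\{\lim x\mid x\in A,\ x\preceq1\}$.
\end{notation}

\begin{itemize}
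\item[(F4)] If $A$ is the image of a path in $\Reps^k$ and $x\preceq1$ for all
$x\in A$, then $\lim A$ is a connected semi-algebraic set
\cite[Proposition 12.43]{BPR}. (The norm attains its maximum on $A$, so one
element of $\R$ bounds all of $A$.)
\end{itemize}

\subsection{Systems with pure leading powers}

\begin{lemma}\label{lem:monic}
Consider a system
\[
Y_j^n=Q_j(Y_1,\ldots,Y_\ell),\qquad \deg Q_j<n,\qquad 1\le j\le\ell.
\]
For each $j$ there is a polynomial $\chi_j(Q;T)$, monic in $T$, which vanishes
at the $j$-th coordinate of every solution. Its coefficients are integer
polynomials of degree at most $\ell n^{\ell+1}$ in the coefficients of $Q$,
depending only on $\ell,n,j$. In particular, the system has finitely many
solutions.
\end{lemma}

\begin{proof}
Let $\mu$ be the vector of the $n^\ell$ monomials with all exponents less than
$n$. Replacing $Y_i^n$ by $Q_i$ lowers the degree. By induction on $s$, a
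monomial of degree at most $s$ is therefore congruent, modulo the system, to a
combination of the entries of $\mu$ whose coefficients are integer polynomials
of degree at most $s$ in the coefficients of $Q$. Hence $Y_j\mu\equiv M_j\mu$
for a square matrix $M_j$ with entries of degree at most $\ell n$. One entry of
$\mu$ is $1$, so the $j$-th coordinate of a solution is an eigenvalue of $M_j$.
Take for $\chi_j$ the characteristic polynomial of $M_j$.
\end{proof}

\section{Connectivity of sublevel sets}\label{sec:conn}

The next result holds over any real closed field. We shall apply it over
$\Reps$.

\begin{proposition}\label{prop:conn}
Let $f\in\R[X_1,\ldots,X_k]$ and $c_0\in\R$ be such that $S=\{f\le c_0\}$ is
bounded. Let $J\subset[1,k]$, $\lambda>0$ and
\[
g=f+\lambda\sum_{j\notin J}(\partial_jf)^2 .
\]
Let $\mathcal N\subset\R^J$ be a finite set containing $\pi_J(\Crit(g))$, and
put
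\[
S^0=\{g\le c_0\},\qquad S^1=S\cap\pi_J^{-1}(\mathcal N).
\]
Then any two points of $S^0\cup S^1$ which are joined in $S$ are joined in
$S^0\cup S^1$.
\end{proposition}

\begin{proof}
Write $A_y=A\cap\pi_J^{-1}(y)$, and let
$Z=\{x\in S\mid\partial_jf(x)=0\text{ for all }j\notin J\}$. We have $f\le g$
everywhere, while $f=g$ and $\nabla f=\nabla g$ on $Z$. In particular
$Z\subset S^0\subset S$. For $c\le c_0$, (F1) gives:
\begin{enumerate}
\item[(a)] every component of $\{f\le c\}_y$ or of $\{f<c\}_y$ meets $Z$;
\item[(b)] every component of $\{g\le c\}$ or of $\{g<c\}$ meets $\Crit(g)$,
and hence $S^1$.
\end{enumerate}
It follows that every component of $S^0\cup S^1$ meets $Z$.

Suppose that the proposition fails. We can then color the components of
$S^0\cup S^1$ red and blue so that some component of $S$ contains points of $Z$
of both colors. Let $c\le c_0$ be the infimum of those $c'$ for which some
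component of $S\cap\{f\le c'\}$ contains points of $Z$ of both colors. This
infimum exists by (F3).

Let $B$ be a component of $\{f<c\}$. It meets $Z$ by (a). All points of
$B\cap Z$ have the same color, because the maximum of $f$ on a path in $B$ is
less than $c$. We call this the color of $B$.

\smallskip\noindent\textbf{Step 1.}
\emph{Every $x\in\overline B\cap S^1$ has the color of $B$.}

Let $y=\pi_J(x)$, and let $C$ be the component of $S_y$ containing $x$. Since
$C\subset S^1$, all of $C$ has the color of $x$. Choose $\rho>0$ such that the
points of $S_y\setminus C$, and the points of the other color, are at distance
more than $\rho$ from $C$. The compact set of points of $S$ at distance exactly
$\rho$ from $C$ misses $S_y$, so it misses $S_{y'}$ for all $y'$ near $y$. Thus,
for $x'\in B$ close enough to $x$, the component of $\{f<c\}_{\pi_J(x')}$
containing $x'$ stays within distance $\rho$ of $C$. This component lies in $B$
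and contains a point of $Z$ by (a). That point has both the color of $B$ and
the color of $x$.

\smallskip\noindent\textbf{Step 2.}
\emph{Every $x\in\overline B\cap Z$ has the color of $B$.}

By Step 1 we may assume $x\notin S^1$. Then $\nabla f(x)=\nabla g(x)\ne0$ and
$g(x)=f(x)\le c$. By (F2) for $g$, the point $x$ lies in the closure of a
component $B'$ of $\{g<c\}$. The set $B'$ lies in a component of $\{f<c\}$,
which must be $B$ by (F2) for $f$. By (b) and Step 1, $B'$ contains a point
having the color of $B$. As $\overline{B'}$ is a connected subset of $S^0$, the
point $x$ has this color too.

\smallskip\noindent\textbf{Step 3.}
Let $E_{\rm red}$ consist of the red points of $Z$ and the closures of the red
components of $\{f<c\}$. Define $E_{\rm blue}$ likewise. By (F2), each point of
$\{f\le c\}\setminus Z$ lies in exactly one set $\overline B$. Together with
Step 2, this shows that the compact sets $E_{\rm red}$ and $E_{\rm blue}$ are
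disjoint and cover $Z\cup\{f\le c\}$. Take disjoint open semi-algebraic
neighborhoods of these two sets. The rest of $S$ is compact and $f>c$ there, so
the neighborhoods cover $S\cap\{f\le c'\}$ for some $c'>c$. No component of
that set contains points of $Z$ of both colors. This contradicts the definition
of $c$.
\end{proof}

\section{The divide and conquer tree}\label{sec:tree}

Fix $k'$ as in Theorem~\ref{thm:mainbis}; the value $k'=k$ is always allowed.
Let $\K\subset\R$ be a subfield containing $\D$, and let $a,b\in V\cap\K^k$.

\begin{notation}
Put $L=\lceil\log_2k'\rceil$, $e_t=2^{t+2}kd$ and $\bar e=e_L$, so that
$2k<\bar e\le8k^2d$. Define elements of $\Reps$ by
\[
\lambda_0=1/\eps,\qquad \lambda_{t+1}=\lambda_t^{\,\bar e^{\,k+3}}.
\]
\end{notation}

\subsection{Description of the tree}

A node is a tuple $(F,I,p,p')$, where $F\in\Reps[X_1,\ldots,X_k]$,
$I\subset[1,k]$ and $p,p'\in\Reps^k$. The root, of level $0$, is
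\[
(\lambda_0P^2,\ [1,k'],\ a,\ b).
\]
Given a node of level $t<L$, let $J$ and $J'$ consist of the first and of the
last $\lceil\card(I)/2\rceil$ elements of $I$, so that $I=J\cup J'$. With
$e=e_t$, set
\begin{align*}
f&=F+\sum_{j\in J}X_j^{2e-2}+\sum_{j\notin J}X_j^{e},\\
g&=f+\lambda_{t+1}\sum_{j\notin J}(\partial_jf)^2,\\
h_v&=f+\lambda_{t+1}\sum_{j\in J}(X_j-v_j)^2\qquad(v\in\Reps^k),\\
\mathcal N&=\pi_J\big(\{p,p'\}\cup\Crit(g)\big),\\
\mathcal B&=\{p,p'\}\cup\{x\mid\pi_J(x)\in\mathcal N,\
\partial_jg(x)=0\text{ for all }j\notin J\}.
\end{align*}
For each pair $(v,v')\in\mathcal B^2$, the node has a \emph{left child}
$(g,J,v,v')$ and a \emph{right child} $(h_v,J',v,v')$. The leaves are the nodes
of level $L$. At a leaf, $I$ has one element.

For $F$ of degree less than $\bar e$ and $i\in[1,k]$, let
\[
\Gamma(F,i)=\{x\in\Reps^k\mid
\partial_jF(x)+\bar e\,x_j^{\bar e-1}=0\text{ for all }j\ne i\}.
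\]
By Lemma~\ref{lem:monic} this set has finite fibers over the $X_i$-axis, so its
dimension is at most one. Let $\Gamma_{a,b}$ be the union of the sets
$\Gamma(F,i)$ over all leaves $(F,\{i\},p,p')$.

\begin{lemma}\label{lem:formula}\leavevmode
\begin{enumerate}
\item At level $t$, $F$ is a polynomial over $\K$, of total degree less than
$e_t$, in $X$, in $\lambda_0,\ldots,\lambda_t$ and in the points $v$ chosen
along the branch. This polynomial depends only on the sequence of left and
right turns.
\item The sets $\mathcal N$ and $\mathcal B$ are finite, and
$\dim\Gamma_{a,b}\le1$.
\item The set $\Gamma_{a,b}$ is defined by $\Phi(1/\eps,X)$, where $\Phi$ is an
existential formula over $\K$ with $O(kL)$ variables and $k^{O(1)}$ atoms of
degree at most $\bar e$. It can be written down with $(kd)^{O(kL)}$ operations.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At the root the degree is at most $2d+1<e_0$. If $F$ has degree less than
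$e$, then $\partial_jf=eX_j^{e-1}+\partial_jF$ has degree $e-1$ for
$j\notin J$. So $g$ and $h_v$ have degree less than $2e$.

(2) The same expression for $\partial_jf$ shows that
\[
g=\sum_{j\in J}X_j^{2e-2}+\lambda_{t+1}e^2\sum_{j\notin J}X_j^{2e-2}
+(\text{terms of lower degree in }X).
\]
Hence Lemma~\ref{lem:monic} applies to the system $\nabla g=0$. It also applies
to the system $\partial_jg=0$, $j\notin J$, once $\pi_J(x)$ is fixed. So
$\mathcal N$, $\mathcal B$ and the tree are finite.

(3) At each level, use $2k$ variables for $v,v'$ and $2k$ variables for two
auxiliary points $w,w'$. Use $k+3$ more variables to obtain $\lambda_{t+1}$
from $\lambda_t$ by successive $\bar e$-th powers. The condition
$v\in\mathcal B$ holds if and only if there is a $w$ with
\[
v\in\{p,p'\}\ \vee\
\Big(\big(w\in\{p,p'\}\vee\nabla g(w)=0\big)\wedge\pi_J(v)=\pi_J(w)\wedge
\bigwedge_{j\notin J}\partial_jg(v)=0\Big),
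\]
and similarly for $v'$. For a given sequence of turns, take the conjunction of
these conditions over all levels, together with the equations of $\Gamma(F,i)$
at the leaf. Then take the disjunction over the $2^L<2k$ sequences, using the
same variables for all of them. Each polynomial involved has $(kd)^{O(kL)}$
monomials, which gives the cost.
\end{proof}

\subsection{Valleys}

\begin{definition}
The \emph{valley} of a non-negative polynomial $F$ over $\Reps$ is
\[
\Val(F)=\{x\in\Reps^k\mid x\preceq1,\ F(x)\preceq1\}.
\]
\end{definition}

A valley need not be semi-algebraic. Along a branch the polynomials increase
pointwise, so the valleys decrease. Since $F\ge\lambda_0P^2\ge0$, we have
$\lim\Val(F)\subset V$ at every node. The next lemma says that, in the limit,
only the coordinates in $I$ remain free in the valley.

\begin{lemma}\label{lem:thin}
Let $(F,I,p,p')$ be a node of level $t$, and let $x^0\in\Val(F)$. The points
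$x\in\Val(F)$ with $\pi_I(x-x^0)\preceq\lambda_t^{-1/2}$ have only finitely
many limits.
\end{lemma}

\begin{proof}
At the root, these limits lie in one fiber of $\pi_{[1,k']}$ on $V$. Assume the
lemma for a node $(F,I,p,p')$ of level $t<L$, and put
$\delta=\lambda_{t+1}^{-1/2}$. We prove it for the children.

\emph{Right child.} Every $x\in\Val(h_v)$, including $x^0$, satisfies
$\pi_J(x-v)\preceq\delta$. So $\pi_{J'}(x-x^0)\preceq\delta$ implies
$\pi_I(x-x^0)\preceq\delta$, and the statement for the parent applies.

\emph{Left child.} If a coordinate $v_j$ of an earlier point occurs in $F$,
then $F\ge(X_j-v_j)^2$. As $x^0\in\Val(F)$, this forces $v_j\preceq1$. By
Lemma~\ref{lem:formula}(1), the coefficients of $F$ as a polynomial in $X$ are
therefore $\preceq\Lambda$, where $\Lambda=\lambda_t^{\bar e}$.

Let $x\in\Val(g)$ satisfy $\pi_J(x-x^0)\preceq\delta$, and write $x=(y,z)$ with
$y=\pi_J(x)$. Since $f\ge0$ and $g(x)\preceq1$, we have
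$\partial_jf(x)\preceq\delta$ for $j\notin J$. The point $z$ is a solution of
the system
\[
Y_j^{e-1}=Q^x_j(Y):=\frac{\partial_jf(x)-\partial_jF(y,Y)}{e},
\qquad j\notin J,
\]
to which Lemma~\ref{lem:monic} applies. The coefficients of $Q^x$ are
$\preceq\Lambda$, and those of $Q^x-Q^{x^0}$ are $\preceq\Lambda\delta$. The
degree of $\chi_j$ in these coefficients is at most $\nu=k\bar e^{\,k+1}$, and
$z_j\preceq1$. Hence
\[
\chi_j(Q^{x^0};z_j)=\chi_j(Q^{x^0};z_j)-\chi_j(Q^{x};z_j)
\preceq\Lambda^{\nu}\delta=\lambda_t^{\,\bar e^{\,k+2}(k-\bar e/2)},
\]
which is infinitesimal. The polynomial $\chi_j(Q^{x^0};T)$ is monic and does
not depend on $x$. Factoring it over the algebraic closure of $\Reps$, we see
that $z_j$ is infinitesimally close to one of its roots. This leaves finitely
many values for each $\lim z_j$, while $\lim y=\lim\pi_J(x^0)$ is fixed.
\end{proof}

\begin{lemma}\label{lem:slide}
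Let $F$ be non-negative of degree less than $\bar e$, and let $i\in[1,k]$.
Every $x\in\Val(F)$ is joined in $\Val(F)\cap\{X_i=x_i\}$ to a point of
$\Gamma(F,i)$.
\end{lemma}

\begin{proof}
Let $G=F+\sum_jX_j^{\bar e}$. The set $\{G\le G(x)\}$ is compact and lies in
$\Val(F)$. Apply (F1) to the restriction of $G$ to $\{X_i=x_i\}$.
\end{proof}

\subsection{The curve associated to the tree}

\begin{proposition}\label{prop:correct}
If $a$ and $b$ are joined in $V$, then they are joined in
$V\cap\lim\Gamma_{a,b}$.
\end{proposition}

\begin{proof}
We prove the following claim by induction from the leaves to the root.
\begin{quote}
If $(F,I,p,p')$ is a node and $p,p'$ are joined in $\Val(F)$, then $\lim p$ and
$\lim p'$ are joined in $V\cap\lim\Gamma_{a,b}$.
\end{quote}
At the root this gives the proposition, because the extension to $\Reps$ of a
path in $V$ lies in $\Val(\lambda_0P^2)$.

Consider a leaf, with $I=\{i\}$, and let $x\in\Val(F)$. The limit of the path
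given by Lemma~\ref{lem:slide} is connected by (F4) and finite by
Lemma~\ref{lem:thin}. It is thus a single point, so
$\lim x\in\lim\Gamma(F,i)$. Hence
$\lim\Val(F)\subset V\cap\lim\Gamma_{a,b}$, and the claim follows from (F4).

Now consider a node which is not a leaf. Choose $c_0\in\R$ above the maximum of
$f$ on a path from $p$ to $p'$ in $\Val(F)$. The set $S=\{f\le c_0\}$ is
bounded by an element of $\R$, since $F\ge0$. In the notation of
Proposition~\ref{prop:conn}, the points $p,p'$ lie in $S^1$, so they are joined
in $S^0\cup S^1$. Hence there is a chain of sets $C_1,\ldots,C_n$, alternately
components of $S^1$ and of $S^0$, with $p\in C_1$, $p'\in C_n$ and
$C_i\cap C_{i+1}\ne\emptyset$.

Let $x\in C_i\cap C_{i+1}$ and $y=\pi_J(x)\in\mathcal N$. The component of
$S^0\cap\pi_J^{-1}(y)$ containing $x$ is a connected subset of both $S^0$ and
$S^1$, so it lies in $C_i\cap C_{i+1}$. By (F1), applied to $g$ on
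$\pi_J^{-1}(y)$, it contains a point $v^i\in\mathcal B$. Put $v^0=p$ and
$v^n=p'$, so that $v^{i-1}$ and $v^i$ are joined in $C_i$.

If $C_i$ is a component of $S^0$, it lies in $\Val(g)$. If it is a component of
$S^1$, then $\pi_J$ is constant on it, so $h_{v^{i-1}}=f\le c_0$ there and
$C_i\subset\Val(h_{v^{i-1}})$. In either case the claim applies to one of the
two children attached to $(v^{i-1},v^i)$. Concatenating the resulting paths
finishes the induction.
\end{proof}

\section{Divide and conquer algorithm}\label{sec:algo}

\subsection{Representations and basic algorithms}\label{sec:prelim}

The \emph{Thom encoding} of a root $\theta\in\R$ of a univariate polynomial is
the list of the signs of its derivatives at $\theta$. A \emph{real univariate
representation} describes a point by rational functions of such a root. A
\emph{curve segment} is the image of a continuous map
$u\mapsto\varphi(u,w(u))$ on an open interval, whose finite ends are given by
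Thom encodings. Here $w(u)$ is the root of a polynomial $r(u,W)$ with a fixed
Thom encoding, and $\varphi$ is a $k$-tuple of rational functions. The
parameter $u$ is the value of a fixed linear form at the point
$\varphi(u,w(u))$. The Annex shows how to make it a coordinate, as it is in
\cite{BR}. Following \cite{BR}, we allow the coefficients to lie in
$\D[\theta]$ for a Thom encoded root $\theta$. We refer to points and curve
segments as \emph{pieces}.

We use two standard algorithms, valid over any subfield $\K$ of $\R$.
\begin{itemize}
\item[(A1)] Given an existential formula with $N$ variables, at most four of
them free, and with at most $s$ atoms of degree at most $s$, where $s\ge2$, one
can compute an equivalent quantifier-free formula. The complexity, and the
number and degrees of the output polynomials, are $s^{O(N)}$
\cite[Theorem 14.16]{BPR}.
\item[(A2)] In a bounded number of variables, one can compute cylindrical
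decompositions, real univariate representations of sample points of their
cells, and signs at these points, and one can eliminate quantifiers. The
complexity and the output degrees are polynomial in the number and degrees of
the input polynomials \cite[Chapters 10--13]{BPR}.
\end{itemize}

\subsection{Computing the limit of a curve}

We cannot afford to eliminate quantifiers with all $k$ coordinates free.
Instead we identify a point with a univariate polynomial, and describe a curve
by a differential equation, which has only three variables.

\begin{proposition}\label{prop:limit}
Let $\Phi$ be an existential formula over $\K$ with $N$ variables and at most
$s$ atoms of degree at most $s$, where $s\ge kd$. Suppose that
$\Phi(1/\eps,X)$ defines a set $\Gamma\subset\Reps^k$ of dimension at most one.
With $s^{O(N)}$ operations in $\K$, one can compute $s^{O(N)}$ pieces of degree
$s^{O(N)}$ which lie in $V$ and cover $V\cap\lim\Gamma$.
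\end{proposition}

\begin{proof}
For a point $x$ and a polynomial $r(T,U,W)$, put
\[
\xi_x(T)=\sum_{j=1}^kx_jT^{j-1},\qquad r[x]=r\big(T,\xi_x(T),\xi_x'(T)\big).
\]
Subscripts $T,U,W$ denote partial derivatives.

\smallskip\noindent\textbf{Step 1.}
\emph{We compute a non-zero $q\in\K[T,U,W]$, of degree at most
$\Delta=s^{O(N)}$, such that $q[x]=0$ for all $x\in\lim\Gamma$.}

The set
$\Omega=\{(\tau,\xi_x(\tau),\xi'_x(\tau))\mid x\in\Gamma,\ \tau\in\Reps\}$ has
dimension at most two. Apply (A1) to the formula defining it, with a fourth
free variable in place of $1/\eps$. By the transfer principle, the result
remains valid over $\Reps$. Let $\tilde q$ be the product of the non-zero
polynomials in the output. Then $\tilde q(1/\eps,\cdot)$ vanishes on $\Omega$,
because $\Omega$ would contain a neighborhood of any of its points where it did
not vanish. Let $n$ be the degree and $q$ the leading coefficient of $\tilde q$
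in its first variable. For $x\in\Gamma$ with $x\preceq1$, and $\tau\in\R$, take
the limit in
\[
\eps^n\,\tilde q\big(1/\eps,\tau,\xi_x(\tau),\xi_x'(\tau)\big)=0.
\]
This gives $q[\lim x](\tau)=0$, as required.

\smallskip\noindent\textbf{Step 2.}
Let $\mathcal R$ be the list of the polynomials $r$ and $r_T+Wr_U$, where $r$
runs over the non-zero derivatives $\partial_U^\alpha\partial_W^\beta q$.
\emph{If $q[x]=0$, then there are $r\in\mathcal R$ and an integer
$\tau\in[0,k\Delta]$ with $r[x]=0$ and $r_W[x](\tau)\ne0$.}

Choose a non-zero $r=\partial_U^\alpha\partial_W^\beta q$ with $r[x]=0$ and
$\alpha+\beta$ maximal. If $r$ involves $W$, then $r_W[x]\ne0$ by maximality.
Otherwise $r$ must involve $U$, and $r_U[x]\ne0$. In that case
$\tilde r=r_T+Wr_U$ satisfies $\tilde r[x]=(r[x])'=0$ and $\tilde r_W=r_U$, and
we replace $r$ by $\tilde r$. Finally, the non-zero polynomial $r_W[x]$ has
degree at most $k\Delta$, so a suitable $\tau$ exists.

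\smallskip\noindent\textbf{Step 3.}
For $r\in\mathcal R$ with $r_W\ne0$, consider the derivation
\[
\mathfrak d=\partial_T+W\partial_U-\frac{r_T+Wr_U}{r_W}\,\partial_W .
\]
By induction, $r_W^{2n}\,\mathfrak d^nU$ is a polynomial of degree at most
$2n\Delta+1$. For each integer $\tau\in[0,k\Delta]$, let
$\varphi_{r,\tau}(u,w)$ be the vector of coefficients of
\[
\sum_{n=0}^{k-1}(\mathfrak d^nU)(\tau,u,w)\,\frac{(T-\tau)^n}{n!},
\]
and let
\[
C_{r,\tau}=\{(u,w)\in\R^2\mid r(\tau,u,w)=0,\ r_W(\tau,u,w)\ne0,\
P(\varphi_{r,\tau}(u,w))=0\}.
\]
Suppose that $x\in V\cap\lim\Gamma$, and take $r,\tau$ from Step 2.
Differentiating $r[x]=0$ gives $\xi_x''=(\mathfrak dW)[x]$, and hence
$\xi_x^{(n)}=(\mathfrak d^nU)[x]$ for all $n$. By Taylor's formula,
\[
x=\varphi_{r,\tau}\big(\xi_x(\tau),\xi_x'(\tau)\big)
\in\varphi_{r,\tau}(C_{r,\tau}).
\]
So the sets $\varphi_{r,\tau}(C_{r,\tau})$, which lie in $V$, cover
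$V\cap\lim\Gamma$.

Each $C_{r,\tau}$ has finite fibers over the $u$-axis. Using (A2), decompose it
into points and graphs over intervals, with constant Thom encoding on each
graph. The images of these cells under $\varphi_{r,\tau}$ are the required
pieces; their parameter $u$ is the linear form $x\mapsto\xi_x(\tau)$. There are
$s^{O(N)}$ pairs $(r,\tau)$. For each of them we perform $s^{O(N)}$ operations
on polynomials of degree $s^{O(N)}$ in at most three variables, since $P$ has
at most $(d+1)^k$ terms and $k\le N$.
\end{proof}

\subsection{Paths and roadmaps}

\begin{algorithm}[Connecting two points]\label{alg:connect}\leavevmode
\begin{itemize}
\item \textbf{Input}: $P$, and points $a,b\in V$ given by real univariate
representations of degrees $D_a,D_b$.
\item \textbf{Output}: a path from $a$ to $b$ in $V$, or the statement that
there is none.
\item \textbf{Complexity and degree bounds}: the complexity and the degrees are
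at most $(D_aD_b)^{O(1)}(kd)^{O(kL)}$. The path has $(kd)^{O(kL)}$ pieces.
\item \textbf{Procedure}:
\item \textbf{Step 1.} Let $\theta_a,\theta_b$ be the roots describing $a,b$.
By (A2), compute a real univariate representation of
$(\theta_a,\theta_b)\in\R^2$, with root $\theta$. From now on work in the
fraction field $\K$ of $\D[\theta]$, so that $a,b\in\K^k$.
\item \textbf{Step 2.} Apply Proposition~\ref{prop:limit} to the formula of
Lemma~\ref{lem:formula}(3). Add $\{a\}$ and $\{b\}$ to the pieces obtained.
\item \textbf{Step 3.} Call two pieces $A,A'$ adjacent if
$(A\cap\overline{A'})\cup(\overline A\cap A')\ne\emptyset$. Find all adjacent
pairs, and for each of them a \emph{junction}, that is, a point of this set.
\item \textbf{Step 4.} If no chain of adjacent pieces leads from $\{a\}$ to
$\{b\}$, report that there is no path. Otherwise take a shortest chain. Output
its junctions, and the part of each segment between its two junctions.
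\end{itemize}
\end{algorithm}

\begin{proof}[Proof of correctness]
The closure of a curve segment is obtained by adding at most two end points,
and it lies in $V$. So a chain does give a path in $V$ from $a$ to $b$.
Conversely, suppose that $a,b$ are joined in $V$. By
Proposition~\ref{prop:correct} they are joined in the union of the pieces. The
pieces reachable from $\{a\}$ form an open and closed subset of this union, so
$\{b\}$ is among them.
\end{proof}

\begin{proof}[Proof of complexity and degree bounds]
In Step 2 we have $s=(kd)^{O(1)}$ and $N=O(kL)$. In Step 3, write
$A=\varphi(C)$ and $A'=\varphi'(C')$ with $C,C'\subset\R^2$, using constant
maps for $\{a\}$ and $\{b\}$. The points of $A\cap\overline{A'}$ are the images
of those $(u,w)\in C$ which satisfy
\[
\forall\rho>0\ \ \exists(u',w')\in C'\quad
\|\varphi(u,w)-\varphi'(u',w')\|^2<\rho .
\]
This formula has five variables, so (A2) applies. In Step 4, the parameter of a
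junction on a segment is the value of a linear form, and (A2) gives its Thom
encoding. Thus Steps 2--4 use $(kd)^{O(kL)}$ operations in $\K$. The same bound
holds for the number of pieces and for their degrees over $\K$.

The polynomial defining $\theta$ has degree $(2D_aD_b)^{O(1)}$. Store an
element of $\K$ as a quotient of two polynomials in $\theta$ over the fraction
field of $\D$, both reduced modulo that polynomial. By (A2), each operation or
sign test in $\K$ then costs $(2D_aD_b)^{O(1)}$ operations in $\D$. Clearing
denominators at the end gives descriptions over $\D[\theta]$ within the stated
bounds.
\end{proof}

\begin{algorithm}[Roadmap of an algebraic set]\label{alg:roadmap}\leavevmode
\begin{itemize}
\item \textbf{Input}: $P$ and $\mathcal A$, as in Theorem~\ref{thm:main}.
\item \textbf{Output}: a roadmap $M$ of $V$ containing $\mathcal A$, and the
number of components of $V$.
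\item \textbf{Complexity and degree bounds}: those of the first item of
Theorem~\ref{thm:main}, with $L$ in place of $\log k$.
\item \textbf{Procedure}:
\item \textbf{Step 1.} Apply Proposition~\ref{prop:limit} to
$\Gamma(\lambda_0P^2,1)$, and let $M_0$ be the union of the pieces obtained.
Form a set $\mathcal A_0$ by taking one point from each piece.
\item \textbf{Step 2.} Run Algorithm~\ref{alg:connect} on every pair in
$(\mathcal A\cup\mathcal A_0)\times\mathcal A_0$.
\item \textbf{Step 3.} Output the union $M$ of $M_0$ and the paths found.
Output also the number of classes of $\mathcal A_0$ under the relation of being
joined in $V$.
\end{itemize}
\end{algorithm}

\begin{proof}[Proof of correctness]
Clearly $M\subset V$ and $\dim M\le1$. Every $x\in V$ belongs to
$\Val(\lambda_0P^2)$. By Lemma~\ref{lem:slide} and (F4), it is joined in
$V\cap\{X_1=x_1\}$ to a point of $M_0$. This proves $\RM_2$. It also shows that
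every component of $V$ contains a piece of $M_0$, and hence a point of
$\mathcal A_0$. Therefore the count is correct and $\mathcal A\subset M$.
Finally, every point of $M$ is joined in $M$ to a point of $\mathcal A_0$, and
two points of $\mathcal A_0$ in the same component of $V$ are joined in $M$.
This proves $\RM_1$.
\end{proof}

\begin{proof}[Proof of complexity and degree bounds]
In Step 1 we have $s=(kd)^{O(1)}$ and $N=k+1$. So the cost of this step, and
the number and degrees of the points of $\mathcal A_0$, are $(kd)^{O(k)}$. Each
point of $\mathcal A\cup\mathcal A_0$ is the first argument of $(kd)^{O(k)}$
calls to Algorithm~\ref{alg:connect}. Summing the bounds for these calls gives
the result.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:mainbis}]
The three tasks are carried out by Algorithm~\ref{alg:roadmap}, by
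Algorithm~\ref{alg:roadmap} with $\mathcal A=\emptyset$, and by
Algorithm~\ref{alg:connect}. Since $L=O(\log k')$, this proves
Theorem~\ref{thm:mainbis}. Theorem~\ref{thm:main} is the case $k'=k$, in which
the hypothesis on the fibers holds for every $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
Apply Algorithm~\ref{alg:connect} with $\D=\mathbb R$ and $D_a=D_b=1$. By (A2),
the path splits into $(kd)^{O(k\log k)}$ arcs on which all coordinates are
monotone. Each arc lies in the unit ball, so its length is at most $2k$.
\end{proof}

\section{Annex: coordinates as parameters}

A curve segment $u\mapsto\varphi(u,w(u))$ can be converted into points and
segments parametrized by coordinates. The cost, and the number and degrees of
the new pieces, are polynomial in $k$ and in the degree of the segment over
$\K$. So the conversion does not affect any of our bounds.

Using (A2), subdivide the segment so that on each part some coordinate $x_i$ is
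strictly monotone. On such a part, the points $(x_i,\tau,u+\tau w)$ with
$\tau\in\R$ form a set of dimension at most two in $\R^3$. Compute by (A2) a
non-zero polynomial $q(X,T,U)$ which vanishes on this set. Treat as separate
pieces the finitely many points where $q(x_i,\cdot,\cdot)=0$.

At any other point there is a derivative $r=\partial_U^\alpha q$ such that
$r(x_i,T,u+Tw)$ vanishes identically in $T$ and $r_U(x_i,T,u+Tw)$ does not. The
latter is then non-zero at some integer $T=\tau\in[0,\deg q]$. Subdivide again,
so that $\alpha$, $\tau$ and the Thom encoding of the root $v=u+\tau w$ of
$r(x_i,\tau,\cdot)$ are constant on each part. Differentiating the identity
with respect to $T$ gives
\[
w=-\frac{r_T(x_i,\tau,v)}{r_U(x_i,\tau,v)},\qquad u=v-\tau w .
\]
Substituting these expressions in $\varphi$ describes the part as a curve
segment with parameter $x_i$.

\end{document}
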